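# MEAN-FIELD LIMITS WITH COULOMB INTERACTION: CONVERGENCE SPEED AND FLUCTUATIONS

Claude

*Autonomous unpublished manuscript*

We consider $N$ particles in $\mathbb R^3$ which repel each other by the exact Coulomb force, in the mean-field scaling. Their velocities are perturbed by a noise which is fixed or vanishes more slowly than any power of $N$. We determine the fluctuations around the McKean–Vlasov limit, out of equilibrium and on an arbitrary finite time interval. Two different scales appear. The empirical measure has Gaussian fluctuations of the classical order $1/\sqrt N$. A single particle, however, is at distance $\sqrt{\log N/N}$ from its limit. The rescaled difference converges in law to the solution of a linear equation driven by a new Brownian motion, whose covariance is Landau's diffusion matrix. We obtain the same speed for the associated mean-field backward equation, and the limit law of its first component.

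**1. Introduction.** Mean-field equations go back to the kinetic theory of charged particles, where the Vlasov equation replaces the $N$-body problem. For smooth forces, the size and the law of the resulting error are classical (Braun and Hepp [4], Sznitman [28]). Buckdahn, Djehiche, Li and Peng [7] studied this error at the level of trajectories and included backward stochastic differential equations (BSDEs); see Gao, Hu and Wen [14] for recent sharp estimates. In [7] the error is of order $1/\sqrt N$, and its limit solves a linear equation driven by an independent Gaussian field. The covariance of this field is that of the interaction kernel. For the Coulomb force
$$K(x)=x/|x|^3,\qquad x\in\mathbb R^3,$$
this covariance is infinite, since $K$ is not locally square integrable.

Singular kinetic systems have seen much recent progress. Lazarovici and Pickl [21] treated the Coulomb force with an $N$-dependent cutoff. With noise and a cutoff, Huang, Liu and Pickl [16] bounded the trajectory error by $N^{-1/3+\varepsilon}$, for a range of small $\varepsilon$. Without cutoff, Bresch, Jabin and Soler [6] treated the noisy Coulomb system in dimension two, Bresch, Duerinckx and Jabin [5] all locally square integrable forces, and Nam and Nguyen [23] the sub-Coulomb range in dimension three. The mean-field limit of the noisy repulsive Coulomb system in dimension three was obtained by Feng and Wang [12]; see also Jiang and Wu [19].

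Fluctuations have been described for classes of singular forces by Duerinckx and Jabin [10] and by Hao, Zhang and Zhao [15]. Near Gibbs equilibrium, the linearized Vlasov equation is derived for the Coulomb force in [9]. To the best of our knowledge, these works leave open both the exact speed and the central limit theorem for the three-dimensional Coulomb system out of equilibrium.

Physics suggests what to expect. Since Landau [20], close encounters are believed to produce a diffusion in velocity, enhanced by the *Coulomb logarithm*. Nota, Velázquez and Winter [24] analyze this effect in approximating random field models. Collisional effects for regular forces are derived by Duerinckx and Saint-Raymond [11] and, for a particle in a free gas, by Bodineau and Le Bris [2].

Our objective is to carry out the program of [7] for the Coulomb particle system itself. More precisely, let $U^i=(X^i,V^i)$, $1\le i\le N$, solve
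$$dX^i_t=V^i_t\,dt,\qquad dV^i_t=\frac1N\sum_{j\ne i}K(X^i_t-X^j_t)\,dt+\sigma_N\,dW^i_t,\tag{1.1}$$
with independent initial values of density $f_0$. With the same initial value and the same Brownian motion, let $\bar U^i=(\bar X^i,\bar V^i)$ solve
$$d\bar X^i_t=\bar V^i_t\,dt,\qquad d\bar V^i_t=F_t(\bar X^i_t)\,dt+\sigma_N\,dW^i_t,\qquad F_t=K*\rho_t.\tag{1.2}$$
Here $\rho_t$ is the density of $\bar X^i_t$. The density $f_t$ of $\bar U^i_t$ solves the Vlasov–Poisson–Fokker–Planck equation.

We prove that the empirical measure of (1.1) satisfies a central limit theorem at scale $\sqrt N$ (Theorem 4.1). For trajectories this scale is wrong, and the exact speed is
$$\lambda=\lambda_N=\sqrt{\log N/N}$$
(Theorems 3.1 and 4.2). The process $\lambda^{-1}(U^1-\bar U^1)$ converges in law to the solution $\hat U=(\hat X,\hat V)$ of
$$d\hat X_t=\hat V_t\,dt,\qquad d\hat V_t=\nabla F_t(\bar X^1_t)\hat X_t\,dt+A_t(\bar U^1_t)^{1/2}\,dB_t,\qquad\hat U_0=0.\tag{1.3}$$
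The Brownian motion $B$ is independent of $(U^1_0,W^1)$, and $A$ is the Landau matrix
$$A_t(x,v)=2\pi\int_{\mathbb R^3}\frac{\Pi_w}{|w|}\,f_t(x,v-w)\,dw,\qquad\Pi_w=I-\frac{w\otimes w}{|w|^2}.\tag{1.4}$$
The coefficients in (1.3) are taken at the limiting noise intensity, which may be zero. Theorems 3.2 and 4.2 also give the consequences for mean-field BSDEs. Our proofs need the noise and the repulsive sign: we do not treat $\sigma_N=0$ or gravitation.

The proof has two main steps. First, we link two particles when their mutual force becomes too large to be removed by Girsanov's theorem. The resulting clusters are small, and we compare them with independent clusters in random Galilean frames. Second, we restart all particles at short time intervals. The short-range force then becomes a sum of conditionally independent, almost centered terms, whose covariance can be computed.

Several ingredients have precedents. Cluster dynamics go back to Sinai [27], and partial Girsanov transforms are used by Jabir, Talay and Tomašević [17]. Splitting the force and using the noise to average its short-range part is an idea of [16]. We also use the second-order Gronwall argument of [21], the $\ell^2$ stability argument of vortex methods [1], and a particle version of the interaction Morawetz inequality [8].

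Section 2 collects preliminaries. Section 3 contains the a priori estimates and the convergence speed, and Section 4 the central limit theorems.

**2. Preliminaries.** We fix $T>0$ and assume throughout:

(H1) *$f_0$ is a smooth, compactly supported probability density on $\mathbb R^6$.*

(H2) *$\sigma_N>0$, $\sigma_N\to\sigma\in[0,\infty)$ and $\log\sigma_N=o(\log N)$.*

The data $\omega^i=(U^i_0,W^i)$, $i\ge1$, are i.i.d., and $(\mathcal F_t)$ is the augmented filtration of the first $N$ of them. By Itô's formula the energy of (1.1) does not explode. Hence (1.1) has a unique global solution, and particles never meet. Objects attached to (1.2) are taken with intensity $\sigma_N$; a superscript $\sigma$ refers to the limiting intensity.

We write $z=(x,v)$, $U^{ij}=U^i-U^j$, $\langle v\rangle=1+|v|$ and $\operatorname{av}a=N^{-1}\sum_ia^i$. The empirical measures of $(U^i_t)$ and $(\bar U^i_t)$ are $\mu_t$ and $\bar\mu_t$, and $d$ is the bounded Lipschitz distance. Convolutions with these measures act on positions. All our constructions are exchangeable in the particle labels.

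All estimates are for $N$ large. An event is *overwhelming* if its complement has probability $O(N^{-L})$ for every $L$. As in random matrix theory, $a\prec b$ means that $\{a\le N^\varepsilon b\}$ is overwhelming for every $\varepsilon>0$, uniformly in labels and auxiliary parameters. This relation survives polynomially many union bounds. It passes to expectations if $Ea^2$ is polynomially bounded and $b\ge N^{-10}$ is deterministic. By (H2), $\sigma_N^{-1}\prec1$.

LEMMA 2.1. *For every $n\ge0$ and $t\le T$,*
$$|\nabla^nf_t(x,v)|\le C_ne^{-|x|-|v|},\qquad\|\nabla^nF_t\|_\infty\le C_n.$$
*Moreover, $f\to f^\sigma$ and $F\to F^\sigma$ uniformly, with all space derivatives.*

PROOF. For each fixed intensity there is a unique global smooth solution. See [3] and [16, Section 1.2] for positive intensity, and [26] for intensity zero. We check uniformity.

Suppose that $|F|\le B$ on $[0,t_1]$. The stochastic flow $\varphi_t$ of (1.2) preserves volume, so $f_t=E[f_0\circ\varphi_t^{-1}]$. The point $\varphi_t^{-1}(x,v)$ lies in the support of $f_0$ with probability at most $C_Be^{-|x|-|v|}$. Hence $\rho$ is bounded, and the classical logarithmic estimate for the field gives
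$$\|\nabla F_t\|_\infty\le C_B\log(2+\|\nabla\rho_t\|_\infty)\le C_B\Big(1+\int_0^t\|\nabla F_s\|_\infty ds\Big).$$
For $n\ge2$, differentiating the flow gives inductively the same linear inequality for $\nabla^nF$. The stated bounds follow on $[0,t_1]$, with constants depending on $B$.

For bounded densities, Loeper's inequality [22] states that $\|K*(\rho-\rho')\|_{L^2}\le C(\|\rho\|_\infty\vee\|\rho'\|_\infty)^{1/2}W_2(\rho,\rho')$. With Gronwall's lemma it yields $\|\bar U^1_t-\bar U^{1,\sigma}_t\|_{L^2}\le C_B|\sigma_N-\sigma|$. Interpolation gives the convergence on $[0,t_1]$. Choosing $B=1+\sup|F^\sigma|$, we conclude by continuity that $t_1=T$ is admissible. $\square$

Let $p_{s,t}(z,z')$ be the transition density of (1.2), with $F$ regarded as given.

LEMMA 2.2. *There is $t_0>0$ such that, for $0<t-s\le t_0$,*
$$|\nabla^n_{z,z'}p_{s,t}(z,z')|\le C_n\big(\sigma_N(t-s)^{3/2}\big)^{-6-n}e^{-|v'-v|}.$$

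PROOF. Put $\theta=t-s$ and $\epsilon=\sigma_N\theta^{3/2}$. The vector
$$\mathsf g=\Big(\theta^{-3/2}\int_s^t(W_{t'}-W_s)dt',\ \theta^{-1/2}(W_t-W_s)\Big)$$
has a fixed nondegenerate Gaussian law. The path $W-W_s$ is the sum of a linear function of $\mathsf g$, of norm $O(\sqrt\theta)$, and an independent process, which we freeze. The endpoint $z'$ satisfies
$$\epsilon^{-1}\big(x'-x-\theta v,\ \theta(v'-v)\big)=\mathsf g+\epsilon^{-1}\int_s^t\big((t-t')F_{t'}(X_{t'}),\ \theta F_{t'}(X_{t'})\big)dt'.$$
All derivatives of positive order of the last term with respect to $(\mathsf g,z/\epsilon)$ are $O(\theta^2)$. For small $\theta$ we can therefore solve globally for $\mathsf g$ as a function of $(z,z')/\epsilon$, with bounded derivatives. Since $|v'-v|\le C(1+|\mathsf g|)$, the change of variables formula gives the result. $\square$

LEMMA 2.3. *Let $m_j$ be finitely many independent continuous processes starting from $0$, with total variations $\|m_j\|$. For $q=2,4$,*
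$$E\sup_t\Big|\sum_j(m_j-Em_j)(t)\Big|^q\le C\,E\Big(\sum_j\|m_j\|^2\Big)^{q/2}.$$

PROOF. Symmetrize with random signs and condition on the $m_j$. Put $S^2=\sum_j\|m_j\|^2$. Along any partition, the squared Euclidean increments of the curve $t\mapsto(m_j(t))_j$ add up to at most $S^2$. So the curve is covered by $1+\varepsilon^{-2}$ balls of radius $\varepsilon S$. Dudley's inequality [29, Section 2.2] completes the proof. $\square$

Finally, fix a radial Schwartz function $\chi$ whose Fourier transform equals $1$ near $0$ and has compact support. Put $\chi_\ell=\ell^{-3}\chi(\cdot/\ell)$ and $K_\ell=\chi_\ell*\chi_\ell*K$. Newton's theorem gives
$$|\nabla^nK_\ell(x)|\le C_n(\ell+|x|)^{-2-n},\qquad|(K-K_\ell)(x)|\le C_n|x|^{-2}(1+|x|/\ell)^{-n},\tag{2.1}$$
and consequently
$$|K_\ell(x)-K_\ell(x')|\le C|x-x'|\,(\ell+|x|\wedge|x'|)^{-3}.\tag{2.2}$$
All moments of $K-K_\ell$ vanish, so
$$\|(K-K_\ell)*\varphi\|_\infty\le C_n\ell^{n+1}\|\nabla^n\varphi\|_\infty.\tag{2.3}$$
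For $\ell<\ell'$ we call $k=K_\ell-K_{\ell'}$ the *band* $[\ell,\ell']$. It satisfies $|k(x)|\le C_n(\ell+|x|)^{-2}(1+|x|/\ell')^{-n}$ and $\|k\|_{L^1}\le C\ell'$.

**3. The Coulomb system and its mean-field limit.**

3.1. *Clusters. A priori estimates.* Put $u=\log^2N$, $a=N^{-1/20}$ and $b=N^{-13/20}$. The *link time* of two particles is
$$t_{ij}=\inf\Big\{t:\ N^{-2}\int_0^t|X^{ij}_s|^{-4}ds\ge a\Big\}.$$
The *cluster* $\mathcal C_i(t)$ is the component of $i$ in the graph with edges $\{t_{jk}<t\}$. Set
$$G^i_t=\frac1N\sum_{j\notin\mathcal C_i(t)}K(X^{ij}_t)-F_t(X^i_t).$$
Let $\tau$ be the minimum of $T$ and the infimum of the times $t$ at which one of the following holds:

- (T1) $|U^i_t|\ge u$ for some $i$;
- (T2) some cluster has more than seven elements;
- (T3) $\int_0^t|G^i_s|^2ds\ge\sigma_N^2$ for some $i$;
- (T4) $d(\mu_t,f_t)\vee d(\bar\mu_t,f_t)\ge N^{-1/30}$.

By left continuity, the clusters $\mathcal C_i=\mathcal C_i(\tau)$ have at most seven elements.

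For an index set $S$ of bounded size, let $\theta_S=\tau\wedge\min\{t_{ij}:i\in S,j\notin S\}$. For $i\in S$, up to time $\theta=\theta_S$,
$$dV^i=\Big(F_t(X^i)+\frac1N\sum_{j\in S\setminus\{i\}}K(X^{ij})+\beta^i\Big)dt+\sigma_NdW^i,\qquad\int_0^\theta|\beta^i|^2dt\le C\sigma_N^2.\tag{3.1}$$
Indeed, $\beta^i=G^i-N^{-1}\sum_{j\in S\setminus\mathcal C_i(t)}K(X^{ij})$. Each term of this sum is present only up to its link time, and $a\le\sigma_N^2$. If $S$ is a union of clusters $\mathcal C_i$, then $\theta_S=\tau$.

Let $Q_S$ be the law on $[0,T]$ of the system (3.1) with $\beta=0$ and independent initial values of density $f_*=ce^{-|x|-|v|}$. Its flow preserves volume, so its one-time densities are bounded. A *Galilean shift* adds $(y+tw,w)$ to all paths of a group. We call it *random* if $y$ and $w$ are independent and uniform on the unit ball.

LEMMA 3.1. *Let $S_1,\dots,S_m$ be disjoint groups of bounded total size, with joint initial density at most $C\prod f_*$. Suppose that each group satisfies (3.1) up to a stopping time $\theta$. Let $U'$ denote the paths continued after $\theta$ with $\beta=0$. Let $U''$ consist of independent groups with laws $Q_{S_l}$, subjected to independent random Galilean shifts. Then, for every $L$, uniformly over measurable $0\le\Psi\le1$,*
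$$E\Psi(U')\prec E\Psi(U'')+N^{-L}.$$

PROOF. Subtract from each group of $U'$ a deterministic shift with $|y|,|w|\le\sigma_N\wedge1$. Internal forces are unchanged, and $F$ changes by $O(\sigma_N)$. The shifted groups thus satisfy (3.1) on $[0,T]$, with initial density at most $C\prod f_*$. The Girsanov density removing the extra drifts has bounded moments of all orders, and so has its inverse. For each $q>1$, Hölder's inequality gives
$$E\Psi(U')\le C_q\big(E_{\otimes Q_{S_l}}\Psi(U+\text{shifts})\big)^{1/q}.$$
Average over the shifts and use Jensen's inequality. Enlarging the range of the shifts to the unit ball costs $(\sigma_N\wedge1)^{-6m}\prec1$. Finally, use $x^{1/q}\le N^{(q-1)L}x+N^{-L}$ with $q$ close to $1$. $\square$

For a nonnegative functional $\phi$ of $C^1$ curves in $\mathbb R^3$, put
$$[\phi]=\sup_\gamma\int_{|y|,|w|\le1}\phi\big((\gamma_t+y+tw)_{t\le T}\big)\,dy\,dw.$$
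The first example is $\phi_0(\gamma)=a\wedge N^{-2}\int_0^{T(\gamma)}|\gamma_t|^{-4}dt$, where $T(\gamma)=T\wedge\inf\{t:|\dot\gamma_t|>2u\}$. The $b$-neighborhood of a curve of length $2uT$ has volume $O(ub^2)$. Integrating in $y$ separately inside and outside this neighborhood, we get
$$[\phi_0]\le C(aub^2+N^{-2}b^{-1})\prec ab^2.\tag{3.2}$$
Note that $Nb^2=N^{-3/10}$.

LEMMA 3.2. (i) *We have $P(|\mathcal C_1|\ge3)\prec N^{-3/5}$. The probability that (T2) causes $\tau<T$ is $\prec N^{-1}$.*

(ii) *Let $0\le\phi\le B$ and $[\phi]\le B'$, with $B,B'\in[N^{-10},N^{10}]$. Let $\phi^j\ge0$ be random variables such that $\phi^j\le\phi(\gamma)$ whenever $\gamma=X^{1j}$ on $[0,\tau]$. Then*
$$E[\phi^2;\,2\notin\mathcal C_1]\prec B',\qquad\sum_{j\ge2}\phi^j\prec B+NB'.$$

PROOF. Call a group of paths *connected* if, for some $t\le T$, its graph $\{t_{ij}\le t\}$ is connected and its relative speeds are at most $2u$ on $[0,t]$. This property is invariant under Galilean shifts. We claim that
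$$Q_S(\text{connected})\prec b^{2(|S|-1)}.\tag{3.3}$$
We argue by induction on $|S|$. At the first time $\theta$ of connection, the graph $\{t_{ij}<\theta\}$ has components $S_1,\dots,S_m$ with $m\ge2$. Each is connected, and they are joined by a tree of pairs with $\phi_0(X^{ij})=a$.

Fix the partition and these pairs. Under $Q_S$, the groups satisfy (3.1) until the first link between two of them, so Lemma 3.1 applies. Integrate the shifts one leaf of the tree at a time. By (3.2), each edge gives a factor $\prec b^2$. This proves (3.3).

Lemma 3.1 and (3.3) show that a given set of size $k$ is a connected union of clusters with probability $\prec b^{2(k-1)}$. Summing over sets containing $1$ gives the first bound in (i). If (T2) causes $\tau<T$, there is a connected union of clusters of size $k\in[8,14]$. Since $N^kb^{2(k-1)}\le N^{-1}$ for such $k$, (i) follows.

For (ii), let $\mathcal D$ be the event that $1,j_1,\dots,j_m$ lie in distinct clusters. Sum over the possible clusters, apply Lemma 3.1, and integrate the shifts of the clusters of $j_1,\dots,j_m$. By (3.3),
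$$E\Big[\prod_{l=1}^m\phi^{j_l};\,\mathcal D\Big]\prec B'^m\Big(\sum_{k=1}^7(Nb^2)^{k-1}\Big)^{m+1}\prec B'^m.$$
The case $m=1$ is the first assertion. Each cluster contributes at most $7B$ to $\sum_j\phi^j$. Expanding the $n$th power by clusters therefore gives $E(\sum_j\phi^j)^n\prec(B+NB')^n$ for every $n$. Markov's inequality completes the proof. $\square$

LEMMA 3.3. *For $i\ne j$ and $\ell>0$, the random variable*
$$\frac1N\int_0^\tau|X^{ij}|^{-2}dt+\frac1\ell\int_0^\tau|V^{ij}|^2\,1_{\{|X^{ij}|\le\ell\}}\,dt$$
*and its second moment are $\prec1$.*

PROOF. Let $S=\mathcal C_i\cup\mathcal C_j$ and $\psi(x)=(\ell^2+|x|^2)^{1/2}$. Apply Itô's formula to each $V^{kn}\cdot\nabla\psi(X^{kn})$, sum over $k,n\in S$, and use (3.1). The boundary terms and the terms containing $F+\beta$ are $O(u)$. The stochastic integrals have bounded integrands, so their maximum over all pairs is $\prec1$, also in $L^2$. What remains is the time integral of
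$$\sum_{k,n}V^{kn}\cdot\nabla^2\psi(X^{kn})V^{kn}+\frac1N\sum_n\sum_{k\ne l}K(X^{kl})\cdot\big(\nabla\psi(X^{kn})-\nabla\psi(X^{ln})\big).$$
Every term is nonnegative by convexity. Since $\nabla^2\psi\ge c/\ell$ on $\{|x|\le\ell\}$, we get the bound on the second integral. For the first, repeat the argument with $\psi(x)=|x|$ and $\nabla\psi(0)=0$, which is allowed because particles never meet. Keep the term $k=i$, $l=n=j$. $\square$

PROPOSITION 3.1. *The probability that (T1), (T2) or (T3) causes $\tau<T$ is $\prec N^{-1}$.*

PROOF. Condition (T2) was treated in Lemma 3.2.

With probability $1-O(N^{-1})$, all initial distances exceed $1/N$ and $|\int_0^tV^k\cdot dW^k|\le u\log N$ for all $k$ and $t\le\tau$. By (3.1), the energy $\frac12\sum|V^k|^2+\frac1N\sum_{k<l}|X^{kl}|^{-1}$ of each cluster then stays below $Cu\log N$. Hence $|U^k|\le C\log^{3/2}N<u$, which excludes (T1).

For (T3), take $\ell=N^{-1/200}$. For $t<\tau$, (T4) and (2.1) give
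$$|G^i_t|\le C\ell+\frac CN\sum_{j\notin\mathcal C_i(t)}|X^{ij}_t|^{-2}(1+|X^{ij}_t|/\ell)^{-2}.$$
Apply Lemma 3.2(ii) to indicators of balls, on a time grid of mesh $1/N$. Since speeds are at most $u$, we obtain
$$\sup_{t\le\tau}\#\{j:|X^{ij}_t|\le\ell'\}\prec N\ell'^3\qquad\text{for }\ell'\ge N^{-1/3}.$$
Summing over dyadic shells, the particles at distance at least $N^{-1/3}$ contribute $\prec\ell$ to $|G^i_t|$. The number of the others is $\prec1$. By the Cauchy–Schwarz inequality, the time integral of the square of their contribution is
$$\prec\sum_jN^{-2}\int_0^{\tau\wedge t_{ij}}|X^{ij}|^{-4}dt\prec a+Nab^2,$$
where we used Lemma 3.2(ii) with $\phi_0$. Thus $\int_0^\tau|G^i|^2dt\prec\ell^2+a$, which excludes (T3) by (H2). $\square$

We next separate the encounters which are very close or slow from the others. For $N^{-3/5}\le\varrho\le N^{-1/2}$, put
$$\mathcal S_\varrho=\{(x,v):|x|\le1,\ |x|(1\wedge|v|)^3\le\varrho\},\qquad\alpha_\varrho=|x|^{-2}1_{\mathcal S_\varrho},\qquad\alpha'_\varrho=|x|^{-3}1_{\{|x|\le1\}\setminus\mathcal S_\varrho},$$
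$$\mathcal N^i=\frac1N\sum_{j\ne i}\int_0^\tau\alpha_\varrho(U^{ij})\,dt,\qquad\mathcal K^{ij}=\frac1N\int_0^\tau\alpha'_\varrho(U^{ij})\,dt.$$

PROPOSITION 3.2. *We have*
$$E\mathcal N^1\prec\varrho,\qquad\sum_j\mathcal K^{1j}\prec\frac1{N\varrho^2},\qquad P(\operatorname{av}\mathcal N>N^{-1/20})\prec N^{-11/20}.$$

PROOF. Let $\|\alpha\|_*=\sup_{v_0}\int_{|v-v_0|\le1}\int\alpha\,dx\,dv$. Then $\|\alpha_\varrho\|_*\prec\varrho$ and $\|\alpha'_\varrho\|_*\prec1$. The functional $\phi=\int_0^T\alpha(\gamma,\dot\gamma)dt$ satisfies $[\phi]\le T\|\alpha\|_*$.

By Lemma 3.3 we may truncate each term of $\mathcal N^1$ at $N$. There are three kinds of terms.

- A term with $j\notin\mathcal C_1$ has expectation $\prec\varrho/N$, by Lemma 3.2(ii).
- A term with $\mathcal C_1=\{1,j\}$ obeys the same bound. This follows from Lemma 3.1, the bounded densities of $Q_{\{1,j\}}$ and $|U^1|,|U^j|\le u$.
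- The terms with $j\in\mathcal C_1$ and $|\mathcal C_1|\ge3$ have total expectation $\prec N^{-3/5}$, by Lemmas 3.2(i) and 3.3.

This proves the first bound.

On the shell $\ell/2<|x|\le\ell\le1$, outside $\mathcal S_\varrho$, we have $\ell>\varrho$ and $|v|^2\ge(\varrho/\ell)^{2/3}$. Summing Lemma 3.3 over dyadic shells gives
$$\mathcal K^{ij}\prec\frac1{N\varrho^2},\qquad\frac1N\int_0^\tau|X^{ij}|\,\alpha'_\varrho(U^{ij})\,dt\prec\frac1{N\varrho}.\tag{3.4}$$
The second bound of the proposition follows by truncation and Lemma 3.2(ii).

For the third, put $\varrho_0=N^{-3/5}$. By (3.4) for $\varrho_0$ and Lemma 3.2(ii), the part of $\mathcal N^i$ coming from $\mathcal S_\varrho\setminus\mathcal S_{\varrho_0}$ is $\prec N^{-2/5}$. The remaining part has expectation $\prec\varrho_0$, and we apply Markov's inequality. $\square$

3.2. *Restarted particles.* Fix $0<\delta\le10^{-4}$ and put
$$r=N^{-1/2-2\delta},\qquad\varrho=N^{-1/2-\delta},\qquad R=N^{-20\delta},\qquad h=T/\lceil N^{10\delta}\rceil.$$
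Constants $C$ will not depend on $\delta$, although the threshold for $N$ may.

We partition $[0,T)$ into *windows* $I$, each with a restart time $s$:

- *long* windows $I=[nh+\delta h,(n+1)h)$, with $s=nh$;
- *short* windows $I=[nh,nh+\delta h)$, with $s=nh-\delta h$.

For $t\in I$, put $s(t)=s$. Let $\check U^j_t$ be the solution of (1.2), with the given field $F$ and noise $W^j$, started from $U^j_s$ at time $s$. In the first window, where $s<0$, we set $\check U^j=\bar U^j$ and take $\mathcal F_s$ trivial.

Let $\mathcal G_s=\mathcal F_s\vee\sigma(\omega^1)$. Given $\mathcal G_s$, the path $\check U^1$ on $I$ is known and the paths $\check U^j$, $j\ge2$, are independent. Let $\nu$ be $1/N$ times the sum of their conditional laws. Within each of the two families, a window ends no later than the next restart time. Conditionally centered contributions of the windows of one family are therefore martingale differences.

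In what follows, $k$ is a band $[\ell,\ell']$ with $r\le\ell<\ell'\le R$.

LEMMA 3.4. *On $\{s<\tau\}$ the following holds for $t\in I$.*

(i) *The time-$t$ density $\check f_t$ of $\nu$ satisfies $|\check f_t-f_t|\le N^{-1/50}\langle v\rangle^{-6}$.*

(ii) *For all $x$ and $j\ge2$, $|E[k(x-\check X^j_t)\mid\mathcal G_s]|\le N^{-10}$.*

(iii) *Let $\gamma$ be a fixed curve, $\theta>0$, $t+\theta\in I$ and $\bar\gamma=(\gamma_{t+\theta}-\gamma_t)/\theta$. Define $(y,w)$ by $\gamma_t-X_t=y$ and $\gamma_{t+\theta}-X_{t+\theta}=y+\theta w$. Under $\nu$, this pair has density*
$$f_t(\gamma_t-y,\bar\gamma-w)+O\big((\sqrt\theta+N^{-1/50})\langle\bar\gamma-w\rangle^{-6}\big).\tag{3.5}$$
*Moreover,*
$$\int\Big(\int_I|k(\gamma_t-X_t)|\,dt\Big)^2d\nu\le C|I|\log(2\ell'/\ell).\tag{3.6}$$

PROOF. In the first window, (i) and (ii) follow from Lemma 2.1 and (2.3). Otherwise $t-s\ge\delta h$, so $(\sigma_N(t-s)^{3/2})^{-1}\prec N^{15\delta}$. Testing $\mu_s-f_s$ against $p_{s,t}(\cdot,z')$ and using Lemma 2.2, we get $|\check f_t-f_t|\prec N^{-1/30+105\delta}$. This proves (i) for $|v|\le2u$. For $|v|>2u$, use the exponential decay in Lemmas 2.1 and 2.2, together with $|V^j_s|\le u$. By (2.3), the quantity in (ii) is $\prec R^{n+1}N^{15\delta(6+n)}$ for every $n$, which proves (ii).

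Fix the noise after time $t$ and let $U_t=(x,v)$. Then $(X_{t+\theta}-X_t)/\theta=v+e$, where
$$|e|\le C\theta+C\sup_{t\le t'\le t+\theta}|W_{t'}-W_t|,\qquad|\partial_ve|\le C\theta^2.$$
A change of variables in $v$, together with (i) and Lemma 2.1, gives (3.5).

Next, $\int|k(y)||k(y+x)|dy\le C(\ell+|x|)^{-1}(1+|x|/\ell')^{-1}$. Hence
$$\iint|k(y)||k(y+\theta w)|\langle\bar\gamma-w\rangle^{-6}dy\,dw\le C\min\Big(\frac1\ell,\frac1\theta,\frac{\ell'}{\theta^2}\Big).\tag{3.7}$$
Integrating in $t$ and $\theta$ gives (3.6). $\square$

The same calculation shows that (3.7) gains a factor $\varepsilon$ when restricted to $|w|\le\varepsilon\le1$. It gains a factor $\ell'$ when the integrand is multiplied by $|y|$.

We now define the short-range and long-range fluctuations
$$M^i_t[k]=\int_0^t1_{\{s(t')<\tau\}}\frac1N\sum_{j\ne i}k(\check X^{ij}_{t'})\,dt',\qquad M^i=M^i[K_r-K_R],$$
$$L^i_t=\int_0^t(K_R*\bar\mu_{t'}-F_{t'})(\bar X^i_{t'})\,dt'.$$
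Let $\check{\mathcal N}^i$ and $\check{\mathcal K}^{ij}$ be defined like $\mathcal N^i$ and $\mathcal K^{ij}$, with $\check U$ in place of $U$ and integration over $\{t:s(t)<\tau\}$.

LEMMA 3.5. (i) *We have*
$$E\sup_t|M^1_t[k]|^2\le\frac CN\log(2\ell'/\ell),\qquad E\sup_t|L^1_t|^2\le C\delta\lambda^2.$$
*If only short windows are retained, the first bound gains a factor $\delta$.*

(ii) *Let $c^j_t=c(t,\omega^1,\omega^j)$ be matrix weights bounded by $1$. If $\ell'\ge R^4$, then*
$$\Big\|\frac1N\sum_j\int_0^Tc^j_t\,dM^j_t[k]\Big\|_{L^2}\le C\ell'N^{-1/2}.$$

(iii) *Proposition 3.2 holds for $\check{\mathcal N}$ and $\check{\mathcal K}$. The total variation of $M^i$ is $\prec N^{-6\delta}$.*

PROOF. (i) The conditional means are negligible by Lemma 3.4(ii). Apply Lemma 2.3 and (3.6) in each window, and Doob's inequality in each family.

For $L^1$, condition on $\omega^1$. The mean is $O(1/N)$ by (2.3). On time intervals of small fixed length, the proof of (3.6) applies to the law of $\bar U^j$ and the kernel $K_R$, with right-hand side $C\min(1/R,1/\theta)$ in (3.7). Lemma 2.3 gives the bound $C\log(1/R)/N$.

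(ii) Condition on $\mathcal G_s$. One window contributes $N^{-2}\sum_{j\ne n}H_{jn}$, where $H_{jn}=\int_Ic^j_tk(\check X^{jn}_t)dt$. By (3.6), the terms with $j=1$ or $n=1$ contribute $O(N^{-1}\sqrt{\log N})$ in $L^2$.

Each other $H_{jn}$ is a function of the conditionally independent variables $\omega^j$ and $\omega^n$. We use its Hoeffding decomposition. The conditional mean given $\omega^j$ is $O(N^{-10})$, by Lemma 3.4(ii). Lemma 3.4(i) gives
$$\sum_j\big|E[H_{jn}\mid\mathcal G_s,\omega^n]\big|\le CN|I|\,\|k\|_{L^1}\le CN|I|\ell'.$$
After centering, these terms are independent in $n$, so they contribute $O(|I|\ell'N^{-1/2})$. The doubly centered terms are orthogonal for distinct unordered pairs. They contribute $O(N^{-1}\sqrt{\log N})$, by (3.6). Summing over the $O(1/h)$ windows proves (ii).

(iii) By Lemma 3.4(i), for $\alpha\ge0$ the conditional means of the terms $N^{-1}\int_I\alpha(\check U^{1j})dt$ add up, over $j$ and the retained windows, to at most $C\|\alpha\|_*$. A variable $0\le\eta\le B$ satisfies $Ee^{\eta/B}\le e^{2E\eta/B}$. Conditioning successively in each family, we see that the sum of these terms, each truncated at $B$, is $\prec B+\|\alpha\|_*$.

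This replaces Lemma 3.2(ii). The proof of the second bound in Lemma 3.3 applies to two restarted particles in one window, with no interaction term. So (3.4) holds in each window, and the proof of Proposition 3.2 carries over. Finally, for $\alpha=|K_r-K_R|$ each term is at most $Ch/(Nr^2)\le CN^{-6\delta}$, and $\|\alpha\|_*\le CR$. $\square$

3.3. *Convergence speed.*

THEOREM 3.1. *Under* (H1) *and* (H2) *there are $p\in(1,2)$ and $C$ such that*
$$E\Big[1\wedge\sup_{t\le T}|U^1_t-\bar U^1_t|^p\Big]\le C\Big(\frac{\log N}N\Big)^{p/2}.$$

We prove a more precise expansion. For $\xi\in(\mathbb R^3)^N$ define
$$(\mathcal A_t\xi)^i=\frac1N\sum_j\nabla K_R(\bar X^{ij}_t)(\xi^i-\xi^j).$$
For $t<\tau$, this operator has norm at most $C$ for the norm $(\operatorname{av}|\xi|^2)^{1/2}$. Indeed, its diagonal part is controlled by (T4) and (2.3), which give
$$\|\nabla K_R*\bar\mu_t-\nabla F_t\|_\infty\le CR^{-4}N^{-1/30}=o(1).\tag{3.8}$$
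For the other part, $\nabla K$ is a bounded Fourier multiplier and $K_R=\chi_R*\chi_R*K$. It therefore suffices to note that
$$\Big\|\frac1N\sum_j\xi^j\chi_R(\cdot-\bar X^j_t)\Big\|_{L^2}^2\le C\,\big\||\chi_R|*\bar\mu_t\big\|_\infty\operatorname{av}|\xi|^2\le C\operatorname{av}|\xi|^2,$$
by the Cauchy–Schwarz inequality and (T4).

On $[0,\tau]$, let $\xi$ solve
$$\dot\xi_t=\int_0^t\mathcal A_{t'}\xi_{t'}\,dt'+L_t+M_t,\qquad\xi_0=0,\tag{3.9}$$
and put $\Xi^i=(\xi^i,\dot\xi^i)$. Gronwall's lemma and Lemma 3.5(i) give
$$\Theta^2:=\operatorname{av}\sup_{t\le\tau}|\Xi_t|^2\le C\operatorname{av}\sup_{t\le\tau}|L_t+M_t|^2,\qquad E\Theta^2\le C\lambda^2.\tag{3.10}$$
Finally, the error made by restarting is
$$\mathcal E^i(t)=\int_0^{t\wedge\tau}\Big|\frac1N\sum_{j\ne i}(K-K_R)(X^{ij})-\dot M^i\Big|\,dt'.$$

PROPOSITION 3.3. *We have*
$$E\sup_{t\le\tau}|U^1_t-\bar U^1_t-\Xi^1_t|+E\,\mathcal E^1(T)\prec N^{-1/2-\delta},\qquad P(\tau<T)\prec N^{-11/20}.$$

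PROOF. STEP 1. Put $\Delta^i(t)=\sup_{t'\le t\wedge\tau}|U^i_{t'}-\bar U^i_{t'}|$ and
$$D^i_t=\int_0^t\Big(\frac1N\sum_{j\ne i}K(X^{ij})-F(X^i)\Big)dt'=V^i_t-\bar V^i_t-\int_0^t\big(F(X^i)-F(\bar X^i)\big)dt'.$$
For $t\le\tau$ we have $|D^i_t|\le C\Delta^i(t)$. After a restart at time $s$,
$$V^i_t-\check V^i_t=D^i_t-D^i_s+\int_s^t\big(F(X^i)-F(\check X^i)\big)dt'.$$
Hence $|X^i_t-\check X^i_t|\le Ch\Delta^i(t)$. This also holds in the first window.

Since $\varrho/r=N^\delta$, (2.1) gives $|K-K_r|\le C\alpha_\varrho+N^{-10}$. For $k=K_r-K_R$ we have
$$|k(x)-k(x')|\le C\big(\alpha_\varrho(z)+\alpha_\varrho(z')\big)+C|x-x'|\big(\alpha'_\varrho(z)+\alpha'_\varrho(z')\big)+N^{-10}.$$
To see this, suppose that $|x|\le|x'|$. Use (2.1) if $z\in\mathcal S_\varrho$ or $|x|>1$, and (2.2) otherwise.

Apply this inequality to $z=U^{ij}$ and $z'=\check U^{ij}$. The matrices $\mathcal K$ and $\check{\mathcal K}$ are symmetric, with row sums $\prec N^{2\delta}$. Since $h\le CN^{-10\delta}$, on an overwhelming event we have, for all $t$,
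$$\operatorname{av}\mathcal E(t)\le C\operatorname{av}(\mathcal N+\check{\mathcal N})+N^{-7\delta}\operatorname{av}\Delta(t)+N^{-1}.\tag{3.11}$$

STEP 2. Put $e^i=X^i-\bar X^i-\xi^i$ and $m_R(x)=(R+|x|)^{-3}$. Then
$$|K_R(X^{ij})-K_R(\bar X^{ij})-\nabla K_R(\bar X^{ij})\xi^{ij}|\le C\big(m_R(X^{ij})+m_R(\bar X^{ij})\big)|e^{ij}|+CR^{-4}|\xi^{ij}|^2.$$
For $|\xi^{ij}|\le R$ this follows from (2.2) and Taylor's formula. Otherwise the last term alone dominates the left side. By (T4), both $m_R*\mu_t$ and $m_R*\bar\mu_t$ are at most $C\log N$ before $\tau$.

Let $y(t)=\operatorname{av}\sup_{t'\le t\wedge\tau}|\dot e_{t'}|$. Subtracting (1.2) and (3.9) from (1.1), we obtain
$$y(t)\le C\log N\int_0^t(t-t')y(t')\,dt'+CR^{-4}\Theta^2+\operatorname{av}\mathcal E(t).$$
Also $\operatorname{av}\Delta(t)\le Cy(t)+\Theta$. Insert (3.11) and absorb the small multiple of $y$. On the overwhelming event, this gives
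$$y(T)\le Ce^{C\sqrt{\log N}}\big(\operatorname{av}(\mathcal N+\check{\mathcal N})+N^{-7\delta}\Theta+R^{-4}\Theta^2+N^{-1}\big).\tag{3.12}$$
Now take expectations in (3.12) and (3.11), using Proposition 3.2, Lemma 3.5(iii) and (3.10). The exceptional event is harmless, because $y(T)$ and $\mathcal E^1(T)$ have polynomially bounded second moments. This proves the first assertion.

STEP 3. In dimension six, $E\,d(\bar\mu_t,f_t)\le CN^{-1/6}$ by [13]. The bounded differences inequality and a time grid then give $\sup_td(\bar\mu_t,f_t)\prec N^{-1/6}$.

Outside an event of probability $\prec N^{-11/20}$, we have $\operatorname{av}(\mathcal N+\check{\mathcal N})\le2N^{-1/20}$ and $\Theta\le N^{-1/10}$. By (3.12), $d(\mu_t,\bar\mu_t)\le N^{-1/25}$ on $[0,\tau]$, which excludes (T4). Proposition 3.1 completes the proof. $\square$

PROOF OF THEOREM 3.1. Take $\delta=10^{-4}$ and $p=1+\delta$. Use (3.10), Proposition 3.3 and the inequality $1\wedge x^p\le x$. $\square$

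We turn to backward equations. As in [7], let $\Phi$ and $g$ be bounded Lipschitz functions. With $\Lambda^i=(U^i,Y^i,Z^{ii})$, consider the system
$$Y^i_t=\frac1N\sum_j\Phi(U^i_T,U^j_T)+\int_t^T\frac1N\sum_jg(\Lambda^i_s,\Lambda^j_s)\,ds-\sum_k\int_t^TZ^{ik}_s\,dW^k_s.$$
With $\bar\Lambda^i=(\bar U^i,\bar Y^i,\bar Z^i)$, the corresponding mean-field BSDE is
$$\bar Y^i_t=\bar\Phi(\bar U^i_T)+\int_t^T\bar g_s(\bar\Lambda^i_s)\,ds-\int_t^T\bar Z^i_s\,dW^i_s,$$
where $\bar\Phi=E\Phi(\cdot,\bar U^1_T)$ and $\bar g_s=Eg(\cdot,\bar\Lambda^1_s)$. Both have unique square integrable solutions, by the contraction arguments of [25] and [7].

THEOREM 3.2. *With $p$ as in Theorem 3.1,*
$$\Big\|\sup_{t\le T}|Y^1_t-\bar Y^1_t|+\Big(\int_0^T\sum_k|Z^{1k}_t-1_{\{k=1\}}\bar Z^1_t|^2dt\Big)^{1/2}\Big\|_{L^p}\le C\lambda.$$

PROOF. Let $n$ be the same norm over an interval $[t-\varepsilon,t]$. By the inequalities of Doob and Burkholder–Davis–Gundy,
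$$n\le C\|Y^1_t-\bar Y^1_t\|_{L^p}+C\Big\|\int_{t-\varepsilon}^t\Big|\frac1N\sum_jg(\Lambda^1,\Lambda^j)-\bar g(\bar\Lambda^1)\Big|ds\Big\|_{L^p},$$
with $C$ independent of $N$. By Theorem 3.1 and exchangeability, replacing all $\Lambda^j$ by $\bar\Lambda^j$ costs $C\lambda+C\sqrt\varepsilon\,n$. What remains is $O(N^{-1/2})$, by independence. The terminal condition is treated in the same way. Choose $\varepsilon$ small and iterate backward from $T$. $\square$

**4. Central limit theorems.**

4.1. *Limit behavior of $\sqrt N(\mu-f)$.* Let $\varphi$ be smooth and bounded, with bounded derivatives, and let $t\le T$. Let $(\varphi_s)_{s\le t}$ solve the adjoint linearized equation
$$\partial_s\varphi_s+v\cdot\nabla_x\varphi_s+F_s\cdot\nabla_v\varphi_s+\frac{\sigma_N^2}2\Delta_v\varphi_s+\mathcal B_s\varphi_s=0,\qquad\varphi_t=\varphi,$$
where
$$\mathcal B_s\psi(x)=\int K(x'-x)\cdot\nabla_v\psi(z')f_s(z')\,dz'.$$
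After an integration by parts in $v'$, Lemma 2.1 shows that $\mathcal B_s$ is bounded on every $C^n_b$. So are the transition operators of (1.2). Duhamel's formula thus gives a unique smooth solution. It converges in every $C^n_b$ to the solution $\varphi^\sigma_s$ for the limiting intensity.

THEOREM 4.1. *Under* (H1) *and* (H2), *the finite-dimensional laws of the field $(t,\varphi)\mapsto\sqrt N\langle\mu_t-f_t,\varphi\rangle$ converge to those of a centered Gaussian field. Its covariance at $(t,\varphi)$ and $(t',\psi)$ is*
$$\operatorname{Cov}_{f_0}(\varphi^\sigma_0,\psi^\sigma_0)+\sigma^2\int_0^{t\wedge t'}\langle f^\sigma_s,\nabla_v\varphi^\sigma_s\cdot\nabla_v\psi^\sigma_s\rangle\,ds.$$

PROOF. Take $\delta=10^{-4}$. Itô's formula gives
$$\langle\mu_t-f_t,\varphi\rangle=\langle\mu_0-f_0,\varphi_0\rangle+\frac{\sigma_N}N\sum_i\int_0^t\nabla_v\varphi_s(U^i_s)\cdot dW^i_s+\mathcal R,$$
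$$\mathcal R=\frac1N\sum_i\int_0^t\nabla_v\varphi_s(U^i_s)\cdot dD^i_s-\int_0^t\langle\mu_s-f_s,\mathcal B_s\varphi_s\rangle\,ds.$$
By Theorem 3.1, replacing $U^i$ by $\bar U^i$ in the stochastic integrals costs $o(N^{-1/2})$ in $L^2$. The first two terms then form an average of i.i.d. centered variables with bounded fourth moments. By the classical central limit theorem, it suffices to show that $\sqrt N\mathcal R\to0$ in probability.

We work on $\{\tau=T\}$. Up to a total variation error $\mathcal E^i(T)+O(N^{-10})$, which is negligible by Proposition 3.3,
$$dD^i_s=K_R*(\mu_s-f_s)(X^i_s)\,ds+dM^i_s.$$

In the integrals against $dM^i$, replacing $U^i$ by $\bar U^i$ costs $\prec N^{-6\delta}\operatorname{av}\Delta(T)$, by Lemma 3.5(iii). This is negligible since $E\operatorname{av}\Delta(T)\le C\lambda$. After the replacement, their average is $O(RN^{-1/2})$ by Lemma 3.5(ii).

Put $\Psi_s(z,z')=\nabla_v\varphi_s(z)\cdot K_R(x-x')$. By (2.3),
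$$\langle f_s\otimes(\mu_s-f_s),\Psi_s\rangle=\langle\mu_s-f_s,\mathcal B_s\varphi_s\rangle+O(N^{-10}).$$
So only $\int_0^t\langle(\mu_s-f_s)^{\otimes2},\Psi_s\rangle ds$ remains. Write $\mu-f=(\mu-\bar\mu)+(\bar\mu-f)$. By independence, the term with $(\bar\mu-f)^{\otimes2}$ is $O(R^{-2}/N)$ in $L^2$. By (T4), the other terms are at most
$$CR^{-4}\operatorname{av}\Delta(T)\,\big(\operatorname{av}\Delta(T)+N^{-1/30}\big).$$
All of them are $o(N^{-1/2})$ in probability. $\square$

4.2. *Limit behavior of $\sqrt{N/\log N}\,(U^1-\bar U^1,Y^1-\bar Y^1)$.*

THEOREM 4.2. *Assume* (H1) *and* (H2).

(i) *Jointly with $\omega^1$, the process $\lambda^{-1}(U^1-\bar U^1)$ converges in law on $C([0,T];\mathbb R^6)$ to the solution $\hat U$ of (1.3)–(1.4).*

(ii) *Suppose that $\Phi,g\in C^2_b$ and that $g$ does not depend on the $Z$-variables. Then, jointly with the convergence in* (i), *$\lambda^{-1}(Y^1-\bar Y^1)$ converges in law on $C([0,T];\mathbb R)$ to the first component of the solution of*
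$$\hat Y_t=\nabla\bar\Phi\cdot\hat U_T+\int_t^T(\nabla_z\bar g_s\cdot\hat U_s+\partial_y\bar g_s\,\hat Y_s)\,ds-\int_t^T\hat Z_s\,dW^1_s-\int_t^T\hat Z'_s\,dB_s.\tag{4.1}$$

*In both limit equations, the coefficients are evaluated along $(\bar U^1,\bar Y^1)$ at the limiting intensity $\sigma$.*

REMARK 4.1. The matrix $A_t(\bar U^1_t)$ is almost surely positive definite, so the speed in Theorem 3.1 cannot be improved. The logarithm comes from distances between $N^{-1/2}$ and $1$. It is half of the usual Coulomb logarithm, which includes distances down to $1/N$. The heuristic reason is that a given particle meets no other much closer than $N^{-1/2}$ in a bounded time.

Let $k^\circ$ be the band $[\ell,\ell']=[N^{-1/2+5\delta},R^4]$. Let $M^{\circ,i}$ be $M^i[k^\circ]$ with only the long windows retained. By Lemma 3.5(i),
$$E\sup_t|L^1_t+M^1_t-M^{\circ,1}_t|^2\le C\delta\lambda^2.\tag{4.2}$$

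LEMMA 4.1. (i) *For weights $c_t=c(t,\omega^1)$ bounded uniformly in $N$,*
$$\max_I\sup_{t\in I}\Big|\int_{\inf I}^tc\,dM^{\circ,1}\Big|=o(\lambda)\qquad\text{in }L^2.$$

(ii) *Put $c_\delta=(1-\delta)(1-170\delta)$. Jointly with $\omega^1$, the process $\lambda^{-1}M^{\circ,1}$ converges in law on $C([0,T];\mathbb R^3)$ to $\sqrt{c_\delta}\int_0^\cdot A^\sigma_t(\bar U^{1,\sigma}_t)^{1/2}dB_t$.*

PROOF. STEP 1. Call $j$ *fast* in $I$ if $\check V^{1j}$ has modulus at least $h^{1/4}$ at the start of $I$ and oscillation at most $2h^{1/3}$ on $I$. Then one component of $\check X^{1j}$ is monotone, with speed at least $h^{1/4}/2$. Hence
$$\frac1N\int_I|k^\circ(\check X^{1j})|\,dt\le\frac C{N\ell h^{1/4}}\le N^{-1/2-2\delta}.\tag{4.3}$$
On an overwhelming event, every $\check V^j$ oscillates by at most $h^{1/3}$ in every window. On this event, a particle which is not fast has $|\check V^{1j}|\le2h^{1/4}$ throughout $I$.

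Split each term of $M^{\circ,1}$ according to whether $j$ is fast, and center both parts given $\mathcal G_s$. The total centering is negligible, by Lemma 3.4(ii). For the part which is not fast, use Lemma 2.3 and (3.7) restricted to $|w|\le2h^{1/4}$. The second moments of its window suprema add up to $O(h^{1/4}\lambda^2)$.

For the fast part, Lemma 2.3, (3.6) and (4.3) bound the sum of the fourth moments of the window suprema by
$$Ch^{-1}\big((h\lambda^2)^2+N^{-1-4\delta}h\lambda^2\big)=o(\lambda^4).$$
The same estimates hold with the weights $c$, which are $\mathcal G_s$-measurable. This proves (i), as well as Lyapunov's condition for the martingale formed by the fast parts.

STEP 2. By Step 1 and the Cauchy–Schwarz inequality, the predictable covariation of this martingale equals, up to $o(\lambda^2)$ in probability, the sum over the retained long windows of $\Sigma_I/N$, where
$$\Sigma_I=\int\Big(\int_Ik^\circ(\check X^1_t-X_t)\,dt\Big)^{\otimes2}d\nu.$$
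Expand the square and use (3.5) with $\gamma=\check X^1$. Replace the density by $f_t(\check X^1_t,\check V^1_t-w)$. On the overwhelming event of Step 1, this changes it by $O((h^{1/3}+|y|)\langle\bar\gamma-w\rangle^{-6})$. By (3.7), the change in $\Sigma_I$ is $o(|I|\log N)$. Extending the integration in $\theta$ to infinity costs $O(\ell'\log N)=o(|I|)$, again by (3.7). Thus
$$\Sigma_I=\int_I\int f_t(\check X^1_t,\check V^1_t-w)\Big[\int_{\mathbb R}\int k^\circ(y)\otimes k^\circ(y+\theta w)\,dy\,d\theta\Big]dw\,dt+o(|I|\log N).$$

The Fourier transform of $k^\circ$ is $-4\pi i\kappa|\kappa|^{-2}m(|\kappa|)$, where $m(|\kappa|)=\hat\chi(\ell\kappa)^2-\hat\chi(\ell'\kappa)^2$. By Plancherel's formula, the bracket equals
$$\frac1{4\pi^2|w|}\int_{\kappa\perp w}16\pi^2\frac{\kappa\otimes\kappa}{|\kappa|^4}m(|\kappa|)^2\,d\kappa=\frac{4\pi\Pi_w}{|w|}\Big(\log\frac{\ell'}\ell+O(1)\Big).$$
Since $\log(\ell'/\ell)=(\frac12-85\delta)\log N$, we obtain
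$$\frac{\Sigma_I}N=(1-170\delta)\lambda^2\int_IA_t(\check U^1_t)\,dt+o(|I|\lambda^2).$$

STEP 3. By Lemma 2.1, $A$ is bounded and Lipschitz in $z$, and it converges uniformly to $A^\sigma$. By Lemma 2.1 and Theorem 3.1, $\check U^1\to\bar U^{1,\sigma}$ uniformly in probability. The long windows fill a fraction $1-\delta$ of time, and $P(\tau=T)\to1$. So the covariation, divided by $\lambda^2$, converges in probability to $c_\delta\int_0^tA^\sigma_s(\bar U^{1,\sigma}_s)ds$.

This limit is a function of $\omega^1$, and $\omega^1$ is measurable for every $\mathcal G_s$. Along subsequences we may therefore apply the functional central limit theorem for martingale arrays [18, Theorem VIII.3.33] conditionally on $\omega^1$. Together with Step 1, this proves (ii). $\square$

PROOF OF THEOREM 4.2. (i) Let $\Upsilon^i=(\zeta^i,\dot\zeta^i)$ solve
$$d\Upsilon^i=J^i\Upsilon^i\,dt+(0,dM^{\circ,i}),\qquad\Upsilon^i_0=0,\qquad J^i_t=\begin{pmatrix}0&I\\ \nabla F_t(\bar X^i_t)&0\end{pmatrix}.$$
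Then $E\sup_t|\Upsilon^i_t|^2\le C\lambda^2$. Moreover, $\Upsilon^i_t$ is an integral against $dM^{\circ,i}$ of a bounded kernel depending only on $\omega^i$. By Lemma 3.5(ii), for $|c|\le1$,
$$\Big\|\frac1N\sum_jc(\omega^1,\omega^j)\Upsilon^j_t\Big\|_{L^2}\le CR^4N^{-1/2}.\tag{4.4}$$

The difference $\xi-\zeta$ solves (3.9) with $L^i+M^i$ replaced by
$$L^i+M^i-M^{\circ,i}+\int_0^\cdot\Big[(\nabla K_R*\bar\mu-\nabla F)(\bar X^i)\,\zeta^i-\frac1N\sum_j\nabla K_R(\bar X^{ij})\,\zeta^j\Big]dt.$$
The last integral is $o(\lambda)$ in $L^2$, uniformly on $[0,\tau]$. This follows from (3.8), (4.4) and $|\nabla K_R|\le CR^{-3}$. The stability estimate (3.10), the bound (4.2) and Proposition 3.3 now give
$$E\Big[1\wedge\sup_{t\le T}|U^1_t-\bar U^1_t-\Upsilon^1_t|\Big]\le C\sqrt\delta\,\lambda.\tag{4.5}$$
By Lemma 4.1(ii) and continuity of the solution map of a linear equation, $\lambda^{-1}\Upsilon^1$ converges in law to $\sqrt{c_\delta}\,\hat U$, jointly with $\omega^1$. Letting $N\to\infty$ and then $\delta\to0$ proves (i).

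(ii) Let $\Gamma^i$ be the bounded $\mathbb R^6$-valued solution of the linear BSDE
$$\Gamma^i_t=E\Big[\nabla\bar\Phi(\bar U^i_T)+\int_t^T\big((J^i)^{\top}\Gamma^i+\partial_y\bar g\,\Gamma^i+\nabla_z\bar g\big)ds\,\Big|\,\mathcal F_t\Big],$$
with coefficients evaluated along $(\bar U^i,\bar Y^i)$. It depends only on $\omega^i$. Put $\tilde U^i=\bar U^i+\Upsilon^i$ and $\tilde Y^i=\bar Y^i+\Gamma^i\cdot\Upsilon^i$. Omitting the label $1$, the product rule gives
$$\tilde Y_t=E\Big[\bar\Phi+\nabla\bar\Phi\cdot\Upsilon_T+\int_t^T\big(\bar g+\nabla_z\bar g\cdot\Upsilon+\partial_y\bar g\,\Gamma\cdot\Upsilon\big)ds-\int_t^T\Gamma\cdot(0,dM^\circ)\,\Big|\,\mathcal F_t\Big].$$

The integrand of $ds$ differs from $N^{-1}\sum_jg(\tilde U^1,\tilde Y^1,\tilde U^j,\tilde Y^j)$ by $o(\lambda)$ in $L^1$, uniformly in time. Indeed, the Taylor remainder is $O(\lambda^2)$. The linear terms in the second pair of arguments are controlled by (4.4). Replacing the remaining empirical averages by expectations costs $O(N^{-1/2})$. The terminal condition is treated in the same way.

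In the last integral, the windows with restart time at least $t$ have negligible conditional mean, by Lemma 3.4(ii). At most one other window contributes, and Lemma 4.1(i) controls it. Together with (4.5), this yields
$$|Y^1_t-\tilde Y^1_t|\le E\Big[\eta+C\int_t^T\big(|Y^1_s-\tilde Y^1_s|+\operatorname{av}|Y_s-\tilde Y_s|\big)ds\,\Big|\,\mathcal F_t\Big],$$
where $\eta\ge0$ does not depend on $t$ and $E\eta\le C\sqrt\delta\,\lambda$.

Exchangeability and Gronwall's lemma give $\sup_tE|Y^1_t-\tilde Y^1_t|\le C\sqrt\delta\,\lambda$. Doob's inequality then gives
$$P\Big(\sup_t|Y^1_t-\tilde Y^1_t|>\varepsilon\lambda\Big)\le C\sqrt\delta/\varepsilon.$$
By Lemma 2.1 and the usual stability of BSDEs, $\Gamma^1\to\Gamma^{1,\sigma}$ uniformly in probability. Letting $N\to\infty$ and then $\delta\to0$, we see that $\lambda^{-1}(Y^1-\bar Y^1)$ converges to $\Gamma^{1,\sigma}\cdot\hat U$, jointly with (i). Since $B$ is independent of $W^1$, the product rule shows that this process solves (4.1). $\square$
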